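\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

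\begin{document}

\title[Planck Scale Mass Equidistribution in Dimension Three]{Planck Scale Mass Equidistribution on Arithmetic Hyperbolic Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish two predictions of Berry's random wave model for every sequence of Hecke--Maa\ss{} forms on a compact congruence hyperbolic three-manifold. The mass equidistributes in almost every ball whose radius is a growing number of wavelengths, however slow the growth, and the local autocorrelation function is $(\sin r)/r$. Both results are unconditional, and no forms are excluded. The proofs combine a delocalisation theorem for Hecke eigenfunctions with velocity averaging and refined decoupling.
\end{abstract}

\maketitle

\section{Introduction}

Berry \cite{Ber77} proposed that a high energy eigenfunction of a chaotic system, inspected on a ball containing many wavelengths, is an isotropic superposition of plane waves whose intensity does not depend on the position of the ball. We prove this, for almost every ball, for all Hecke--Maa\ss{} forms on compact congruence hyperbolic three-manifolds.

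\subsection{Small Scale Mass Equidistribution}

Let $F$ be a number field with exactly one complex place, and let $D$ be a quaternion division algebra over $F$ that is ramified at every real place. Put $G = \PGL_2(\C)$, $K = \mathrm{PU}(2)$, and
\[Y = D^{\times} \mathbb{A}_F^{\times} \backslash (D \otimes \mathbb{A}_F)^{\times} / K_{\R} K_f, \qquad X = Y/K.\]
Here $K_{\R}$ is the product of the groups at the real places and $K_f$ is a compact open subgroup of the finite ad\`{e}lic points. Then $X$ is a finite union of compact congruence quotients of $\Hb^3 = G/K$, possibly with orbifold points, and $Y$ is its frame bundle. Both carry the invariant probability measure $\mu$.

A \emph{Hecke--Maa\ss{} form} is a function $\phi$ on $X$ with $\|\phi\|_2 = 1$ that is an eigenfunction of the Hecke operators at the good primes and of the Laplacian, with eigenvalue $1 + t^2$. We always assume that $t \geq 1$. Let $m_{\phi}(w)$ be the mean of $|\phi|^2$ over the connected component containing $w$, so that $m_{\phi} = 1$ if $X$ is connected. Let $B_R f(w)$ be the mean of (the lift of) $f$ over the ball in $\Hb^3$ of radius $R$ centred at $w$.

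Quantum unique ergodicity says that $B_R |\phi|^2 - m_{\phi} \to 0$ as $t \to \infty$ with $R$ fixed. For Hecke--Maa\ss{} forms, this is due to Lindenstrauss \cite{Lin06} on compact surfaces and to Shem-Tov and Silberman \cite{SS22} in dimension three. The random wave model predicts that it persists in most balls down to the Planck scale $1/t$. Humphries and Khan formulated this for surfaces \cite[Conjecture 1.5]{HK20}, and in our setting their conjecture reads as follows.

\begin{conjecture}
\label{conj}
If $R \gg t^{-a}$ for some $a < 1$, then $B_R |\phi|^2 - m_{\phi}$ tends to zero in measure as $t \to \infty$.
\end{conjecture}

On surfaces, Humphries \cite{Hum18} proved this for level one Eisenstein series, and for level one cusp forms under the generalised Lindel\"{o}f hypothesis. Humphries and Khan \cite[Theorem 1.7]{HK20} proved it for the thin family of dihedral forms. In dimension three, Chatzakos, Frot, and Raulf \cite{CFR20} obtained equidistribution for cusp forms on Bianchi orbifolds when $a < 2/5$, again under the Lindel\"{o}f hypothesis. They also showed that it can fail at special centres when $a > 3/4$, so that an exceptional set of centres must be allowed. On general negatively curved manifolds, the known results concern logarithmically small balls and subsequences of density one \cite{Han15,HR16}.

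\subsection{The Autocorrelation Function}

For a frame $g \in Y$, let
\[\phi_g(x) = \phi(g \exp(x/t)), \qquad x \in \R^3,\]
where $\R^3$ is identified with the tangent space to $\Hb^3$ at the origin. This is $\phi$ in normal coordinates, magnified to have frequency one. Berry's prediction is that the average of $\phi_g(x + y) \overline{\phi_g(x)}$ over a large set of $x$ is the Fourier transform of the uniform measure on the unit sphere, namely $\sin |y| / |y|$. The case $y = 0$ is equidistribution of mass. The other values of $y$ assert that all directions of propagation are equally represented near almost every point.

\subsection{Results}

We prove Conjecture \ref{conj} in a stronger form, which requires only that $tR \to \infty$.

\begin{theorem}
\label{Planckthm}
Along any sequence of Hecke--Maa\ss{} forms $\phi$ and radii $0 < R \leq 1$ with $tR \to \infty$,
\[\int_X \left| B_R |\phi|^2 - m_{\phi} \right| \, d\mu \to 0.\]
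Moreover, there exists $c > 0$ such that for $1/t \leq R \leq R' \leq 1$,
\begin{equation}
\label{twoscales}
\int_X \left| B_R |\phi|^2 - B_{R'} |\phi|^2 \right| \, d\mu \ll (tR)^{-c} + R'^{c}.
\end{equation}
\end{theorem}

\begin{theorem}
\label{autothm}
For each $y \in \R^3$ and along any sequence of Hecke--Maa\ss{} forms,
\[\lim_{L \to \infty} \limsup_{t \to \infty} \int_Y \left| \frac{3}{4\pi L^3} \int_{|x| \leq L} \phi_g(x + y) \overline{\phi_g(x)} \, dx - m_{\phi}(g) \frac{\sin |y|}{|y|} \right| \, d\mu(g) = 0.\]
\end{theorem}

To reach balls of so few wavelengths, we need estimates that lose no function of $t$ at all. One of these is the following.

\begin{theorem}
\label{Lpthm}
There exists $p > 2$ such that $\|\phi\|_p \ll 1$ for every Hecke--Maa\ss{} form $\phi$ on $X$.
\end{theorem}

For comparison, Sogge's bound \cite{Sog88} is $\|\phi\|_p \ll t^{1/2 - 1/p}$ for $2 < p \leq 4$. Hou \cite{Hou24} has improved it by a small power of $t$ for $2 < p < 4$.

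\begin{remark}
These results concern the quadratic statistics of $\phi$. We do not prove that its values are Gaussian, nor do we evaluate its fourth moment. Our exponent $p$ is very close to $2$. The first assertion of Theorem \ref{Planckthm} comes without a rate because Lemma \ref{QUElemma}, which treats balls of fixed radius, has none.
\end{remark}

\subsection*{Notation}

Constants may depend on $Y$ and on fixed exponents and test functions, and $\e$ is an arbitrarily small positive number. For $p > 2$, we set
\[\theta = \frac{1}{2} - \frac{1}{p}.\]
Right translation on $Y$ is denoted by $\rho$. The upper unipotent, diagonal, and lower unipotent subgroups of $G$ are $N$, $A$, and $N^{-}$. The letter $Z$ denotes a member of a fixed basis of the real Lie algebra of $G$, made up of bases for these three subgroups. Finally, $D_r$ is the disc $|b| \leq r$ in $\C$.

\subsection{Elements of the Proofs}

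The theorems are deduced in Section \ref{deductionsect} from three propositions. The first contains all of the arithmetic.

Let $T_{\pp}$ be the Hecke operator at a good prime $\pp$, normalised so that the Ramanujan conjecture reads $|\lambda(\pp)| \leq 2$, and let $T_{\pp^2} = T_{\pp}^2 - 1$. Both operators preserve positivity. We call a function $v \geq 0$ on $Y$ \emph{Hecke subharmonic} if
\[v \leq (T_{\pp} + T_{\pp^2}) v \quad \text{for every good prime $\pp$.}\]
Since $|\lambda| + |\lambda^2 - 1| \geq 1$ for real $\lambda$, the absolute value of a Hecke eigenfunction has this property. It is preserved by countable suprema and by averages of right translates.

For $s \geq 1$, we call a smooth function $v$ on $Y$ \emph{$s$-regular} if
\[\|Z_1 \cdots Z_n v\|_2 \leq C_n s^j \qquad (n \geq 0),\]
where $j$ is the number of the $Z_i$ that are tangent to $N^{-}$. The constants $C_n$ are regarded as fixed.

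\begin{proposition}
\label{delocprop}
For every $\eta > 0$, there exists $c > 0$, independent of the $C_n$, such that
\[\|1_E v\|_2 \ll s^{-c}\]
for every $s$-regular Hecke subharmonic function $v$ and every measurable $E \subset Y$ with $\mu(E) \leq s^{-\eta}$.
\end{proposition}

Next, the translates of $\phi$ generate a spherical principal series representation of $G$. Write $\Phi$ for its isometric embedding in $L^2(Y)$ and $v_0$ for the spherical vector, so that $\Phi(v_0) = \phi$. The smooth vectors are the products $\beta v_0$ with $\beta \in C^{\infty}(S^2)$. Informally, $\Phi(\beta v_0)$ is the part of $\phi$ that travels in the directions selected by $\beta$.

\begin{proposition}
\label{capprop}
For every $0 < \eta \leq 1/100$, there exists $p > 2$ with the following property. If $r \geq 1$ and $\beta$ is supported in a cap of radius $1/r$, with derivatives of order $j \leq 2$ bounded by $r^j$, then
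\[\|\Phi(\beta v_0)\|_p \ll r^{-1 + 2\eta\theta}\]
uniformly in $\phi$.
\end{proposition}

Define $\GG(\beta \otimes \overline{\beta'}) = \Phi(\beta v_0) \overline{\Phi(\beta' v_0)}$, and extend $\GG$ by linearity and continuity to kernels $\kappa \in C^{\infty}(S^2 \times S^2)$. Thus $\GG(1) = |\phi|^2$. The last proposition says that $\GG(\kappa)$ hardly fluctuates at the scales between the wavelength and $1$.

\begin{proposition}
\label{decompprop}
Let $p$ be the exponent in Proposition \ref{capprop} for $\eta = 1/100$, and fix $\kappa$. There exists $c > 0$ such that for $1/t \leq \ell \leq \ell' \leq 1$, we may write
\[\GG(\kappa) = \ell \sum_Z Z f_Z + f^{\flat} + f^{\sharp},\]
where, for every $Z$,
\[\|f_Z\|_{p/2} \ll 1, \qquad \|f^{\flat}\|_{p/2} \ll (t\ell)^{-c} + \ell'^{c}, \qquad \|Z f^{\sharp}\|_{p/2} \ll 1/\ell'.\]
\end{proposition}

\subsection{A Sketch of the Proofs and the Structure of the Paper}

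Section \ref{modelsect} sets up the local analysis, and Proposition \ref{delocprop} is proved in Section \ref{delocsect}. We average the inequality $v \leq (T_{\pp} + T_{\pp^2}) v$ over primes whose norm is a small power of $s$. By a zero density estimate, the averaged operator is small on all but a few automorphic representations. We cannot show that these exceptions are absent. However, the archimedean parameters that occur in $v$ are at most about $\sqrt{s}$. Each component of $v$ is therefore a sum of wave packets that are governed by Proposition \ref{delocprop} at the scale $\sqrt{s}$. This lets us decrease $\eta$ by a fixed factor, and we iterate.

Section \ref{velocitysect} uses the fact that mass travelling in a given direction is nearly constant along that direction. A spatial oscillation of the total mass can then be carried only by the few directions orthogonal to it. This gives a power saving at each intermediate scale, in terms of the $L^p$-norms attached to smaller caps. In Section \ref{capsect}, refined decoupling bounds the $L^p$-norm attached to a cap in terms of its local mass. The two estimates close up to give Propositions \ref{capprop} and \ref{decompprop}. The automorphic and Euclidean tools are collected in Appendices \ref{autoappendix} and \ref{decouplingappendix}.

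\subsection{Related Results and Methods}

The proofs in \cite{Hum18,HK20} expand the variance of $B_R |\phi|^2$ in triple product $L$-functions, and require moment bounds of subconvex strength. We work in $L^{p/2}$, with $p/2$ barely greater than $1$, and use no central $L$-values. On the modular surface, Ki \cite{Ki23} has bounded the fourth moment, and Zhu \cite{Zhu26} has recently evaluated it. Their arguments use the Fourier expansion at the cusp, together with the fact that four unit vectors in the plane that sum to zero cancel in pairs. Neither is available here.

The principle that the Hecke relations push mass onto Hecke neighbours goes back to Rudnick and Sarnak \cite{RS94} and to Bourgain and Lindenstrauss \cite{BL03}. The pairing of $T_{\pp}$ with $T_{\pp^2}$ is that of Iwaniec and Sarnak \cite{IS95}, and Lemma \ref{dominationlemma} is in the spirit of Bernstein and Reznikov \cite{BR02}. Velocity averaging comes from kinetic theory \cite{GLPS88}. Decoupling \cite{BD15} is transferred to variable coefficients by induction on scales in \cite{BHS20}, and the splitting of a square function by frequency is used in \cite{GMW24}. Wan and Yang \cite{WY26} have removed the $\e$-loss from subcritical decoupling. We do not use their theorem, since the loss that we must remove is already present in the bound for a single wave packet.

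\section{Proofs of Theorems \ref{Planckthm}, \ref{autothm}, and \ref{Lpthm}}
\label{deductionsect}

We assume the three propositions. Theorem \ref{Lpthm} follows from Proposition \ref{capprop} and a partition of unity. Expanding $\kappa$ in products of spherical harmonics, we see likewise that $\|\GG(\kappa)\|_{p/2}$ is bounded by a fixed $C^n$-norm of $\kappa$.

We next need equidistribution at the macroscopic scale. This is the subject of \cite{SS22}, but it also follows quickly from Proposition \ref{capprop}.

\begin{lemma}
\label{QUElemma}
As $t \to \infty$, the functions $\GG(\kappa) - m_{\phi} \int_{S^2} \kappa(\omega,\omega) \, d\omega$ tend weakly to zero. Here $d\omega$ is the uniform probability measure.
\end{lemma}

\begin{proof}
We use the standard construction of the microlocal lift \cite[Sections 3 and 4]{SV07}. After passing to a subsequence, it provides an $A$-invariant probability measure $\nu$ on $Y$ such that
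\[\int_Y \Psi \GG(\kappa) \, d\mu \to \int_K \int_Y \kappa(k\omega_0,k\omega_0) \Psi(gk^{-1}) \, d\nu(g) \, dk\]
for all smooth $\Psi$ and $\kappa$, where $\omega_0 \in S^2$ is fixed by $A$. It suffices to show that $\nu(\Psi) = 0$ for smooth $\Psi$ on the unit tangent bundle $Y/(A \cap K)$ with mean zero on each component.

Take $\kappa = r^2 \beta \otimes \overline{\beta}$, where $\beta$ is a bump function on a cap of radius $1/r$ about $\omega_0$ and $\|r\beta\|_2 = 1$. The limiting measure $\nu_r$ is an average of translates of $\nu$ by elements within $O(1/r)$ of the identity. By Proposition \ref{capprop} and H\"{o}lder's inequality,
\[\nu_r(E) \ll_{\eta} \left(r^{2\eta} \mu(E)\right)^{2\theta}\]
for open sets $E$, where $\theta > 0$ depends on $\eta$.

Let $\Psi_r$ be the average of $\Psi$ along the geodesic flow for time $\frac{1}{2} \log r$. Its Lipschitz constant is $O(r^{1/2})$, so
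\[\nu(\Psi) = \nu(\Psi_r) = \nu_r(\Psi_r) + O(r^{-1/2}).\]
The large deviation theorem for Anosov flows \cite{Kif90}, applied on a finite cover if necessary, gives $\mu(\{|\Psi_r| > \e\}) \ll r^{-c(\e)}$ with $c(\e) > 0$. Choosing $\eta < c(\e)/2$ and letting $r \to \infty$, we find that $|\nu(\Psi)| \leq \e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Planckthm}]
All errors are measured in $L^{p/2}(Y)$. Regard $B_R$ as right convolution on $Y$ with a bi-$K$-invariant probability density. The derivatives of this density have total variation $O(1/R)$, so $\|B_R Z f\|_{p/2} \ll R^{-1} \|f\|_{p/2}$. Moreover, $B_R f$ differs from the $K$-average of $f$ by $O(R \max_Z \|Zf\|_{p/2})$. Proposition \ref{decompprop} therefore gives
\[\left\|B_R |\phi|^2 - B_{R'} |\phi|^2\right\|_{p/2} \ll \frac{\ell}{R} + (t\ell)^{-c} + \ell'^{c} + \frac{R'}{\ell'}.\]
Taking $\ell = (R/t)^{1/2}$ and $\ell' = R'^{1/2}$ proves \eqref{twoscales}.

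For fixed $R'$, Lemma \ref{QUElemma} and Theorem \ref{Lpthm} show that $B_R |\phi|^2 - m_{\phi} \to 0$ in $L^1$, uniformly for $R' \leq R \leq 1$. We combine this with \eqref{twoscales} and let $R' \to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{autothm}]
With a suitable identification of $S^2$ with the unit sphere of $\R^3$, the element $\exp(x/t)$ sends $\beta v_0$ to $(e^{ix \cdot \omega} \beta + O(1/t)) v_0$. The error is small in every $C^n$-norm when $x$ is bounded and $\beta$ is fixed. Put $\kappa(\omega,\omega') = e^{iy \cdot \omega}$. Let $\mathcal{B}$ be the average of $\rho(\exp(x/t) k)$ over $|x| \leq L$ and over $k \in K$ within $L/t$ of the identity. The average over $x$ in the theorem is then $\mathcal{B} \GG(\kappa) + O_L(1/t)$ in $L^{p/2}$.

We apply Proposition \ref{decompprop} with $\ell = \sqrt{L}/t$ and $\ell' = 1/\sqrt{L}$, and we may assume that $c \leq 1$. As before, $\|\mathcal{B} Z f\|_{p/2} \ll (t/L) \|f\|_{p/2}$, so that
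\[\mathcal{B} \GG(\kappa) = f^{\sharp} + O(L^{-c/2}) + o(1)\]
as $t \to \infty$. The same formula holds for $\rho(m) \GG(\kappa)$, where $m$ is a smooth probability density supported within $1/L$ of the identity and independent of $t$. By Lemma \ref{QUElemma}, $\rho(m) \GG(\kappa) - m_{\phi} \sin |y| / |y|$ tends to zero uniformly.
\end{proof}

\section{Wave Packets in the Line Model}
\label{modelsect}

\subsection{The Line Model}

Let $\sigma$ be an irreducible tempered representation of $G$. Let $\Phi$ be an isometric equivariant embedding of $\sigma$ in $L^2(Y)$ whose image consists of Hecke eigenfunctions. There is a character
\[\chi(z) = \exp(i \Re(\Lambda \log z)), \qquad \Lambda \in \R + i\Z,\]
of $\C^{\times}$ such that $\sigma$ is realised on $L^2(\C)$ by
\begin{equation}
\label{action}
(\sigma(g^{-1}) w)(b) = |cb + d|^{-2} \chi(cb + d)^2 w(gb).
\end{equation}
Here $g$ is represented by a matrix of determinant $1$ with bottom row $(c,d)$. The element $n(x) \in N$ sends $w(b)$ to $w(b - x)$. For each $g \in Y$, the map $w \mapsto \Phi(w)(g)$ is a distribution on $\C$. We constantly use the fact that $\|\Phi(w)\|_p$ is unchanged when $w$ is translated by $G$.

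For the representation generated by $\phi$, we have $\Lambda = t$ and $v_0(b) = \pi^{-1/2} (1 + |b|^2)^{-1 + it}$, and $S^2$ is the Riemann sphere.

\begin{lemma}
\label{dominationlemma}
Let $1 \leq T \leq 1 + |\Lambda|$ and $s = (1 + |\Lambda|)/T$. There is an $s$-regular Hecke subharmonic function $u_T$, with constants $C_n$ independent of $\sigma$ and $T$, such that
\[|\Phi(w)| \ll T \|w\|_{(T)} u_T, \qquad \|w\|_{(T)} = \sum_{j = 0}^{2} T^{-j} \|\nabla^j w\|_2,\]
for every $w$ supported in $D_3$.
\end{lemma}

\begin{proof}
Let $u = T^{-1} \sup |\Phi(w)|$, the supremum being over smooth $w$ supported in $D_4$ with $\|w\|_{(T)} \leq 1$. A countable set of $w$ suffices, so $u$ is Hecke subharmonic. Expand $w$ in a Fourier series on a large square and insert a fixed cutoff. This writes $w$ as a combination of fixed functions $w_n$, $n \in \Z^2$, with $\|w_n\|_2 \ll 1$. By the Cauchy--Schwarz inequality,
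\[u^2 \ll T^{-2} \sum_{n \in \Z^2} (1 + |n|/T)^{-4} |\Phi(w_n)|^2,\]
whence $\|u\|_2 \ll 1$.

Write elements near the identity as $h = n^{-}(x) h'$, with $n^{-}(x) \in N^{-}$ and $h' \in AN$. Let $m$ be a probability density that is a multiple of a fixed bump function of $(sx,h')$ with small support. Put $u_T = \rho(m) u$. Conjugation by $n^{-}(x)$ gives a vector tangent to $AN$ a component of size only $O(|x|)$ along $N^{-}$. Hence left differentiation of $m$ costs $O(1)$ along $AN$ and $O(s)$ along $N^{-}$, and $u_T$ is $s$-regular.

For $h$ in the support of $m$, the $j$-th derivatives of the multiplier in \eqref{action} are $O(T^j)$. So $\sigma(h^{-1}) w$ is supported in $D_4$ and has norm $O(\|w\|_{(T)})$. Thus
\[|\Phi(w)(g)| = |\Phi(\sigma(h^{-1}) w)(gh)| \ll T \|w\|_{(T)} u(gh),\]
and we integrate against $m(h)$.
\end{proof}

\subsection{Two Families of Vectors}

We treat two cases together.
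\begin{itemize}
\item In the \emph{spherical case}, $\Lambda = t$ and $Q(b) = |b|^2$.
\item In the \emph{toral case}, $\Lambda$ is arbitrary and $Q(b) = b^2$.
\end{itemize}
They describe pieces of $K$-invariant and of $A$-invariant vectors respectively. In both cases, $\chi(Q(z)) = \chi(z)^2$. Fix a small $\delta_0 > 0$ and put $k = 50$. For $0 < \delta \leq \delta_0$, let
\[e_{\delta}(b) = \chi(1 + \delta Q(b)), \qquad M_n(\delta) = \sup \|\Phi(\beta e_{\delta})\|_p,\]
the supremum being over $\beta$ supported in $D_1$ with $\|\beta\|_{C^n} \leq 1$. Lemma \ref{dominationlemma} gives the initial bound
\begin{equation}
\label{initial}
M_2(\delta) \ll (1 + |\Lambda| \delta)^2 \|u_1\|_p.
\end{equation}
For $r \geq 1$, an \emph{$r$-bump of order $n$} is a function supported in the intersection of $D_4$ with a disc of radius $O(1/r)$, whose derivatives of order $j \leq n$ are $O(r^j)$.

\begin{lemma}
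\label{rescalinglemma}
If $\beta$ is an $r$-bump of order $n$, then $\|\Phi(\beta e_{\delta})\|_p \ll r^{-1} M_n(\delta/r^2)$. Furthermore,
\begin{equation}
\label{Besov}
M_2(\delta) \ll \sum_{j \geq 0} 2^{-j} M_k(4^{-j} \delta).
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity, we may assume that $\beta$ is supported within $1/(4r)$ of a point $b_0$. With $a = 1 + \delta Q(b_0)$, we have
\[1 + \delta Q(b_0 + b) = a \left(Q(1 + xb) + \delta Q(b/a)\right),\]
where $x = \delta \overline{b_0}/a$ in the spherical case and $x = \delta b_0/a$ in the toral case. Make the substitution $b' = rb/(a(1 + xb))$. By \eqref{action}, $\beta e_{\delta}$ is a $G$-translate of $r^{-1} \beta' e_{\delta/r^2}$, where $\beta'$ is supported in $D_1$ and bounded in $C^n$. This proves the first assertion.

For the second, convolve with an even compactly supported mollifier at the scales $2^{-j}$ and telescope. A function bounded in $C^2$ becomes $\sum_j 4^{-j} \beta_j$, where $\beta_j$ is a sum of $O(4^j)$ functions that are $2^j$-bumps of order $k$. Now apply the first assertion.
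\end{proof}

\subsection{Linearisation}
\label{linearsect}

Let $r$ be a large constant, and suppose that $T = |\Lambda| \delta$ is large in terms of $r$. Let $z = (z_1,z_2)$ range over $\C \times \R = \R^3$ in the spherical case and over $\C^2 = \R^4$ in the toral case. Put
\[\gamma(b) = \frac{(2b,Q(b))}{1 + \delta Q(b)}, \qquad \langle z,\gamma \rangle = \Re(z_1 \gamma_1 + z_2 \gamma_2).\]
Since $Q(\gamma_1) = 4\gamma_2(1 - \delta \gamma_2)$, the image of $D_4$ is a graph $\gamma_2 = Q(\gamma_1)/4 + O(\delta)$. It is a uniformly elliptic surface in the spherical case and a holomorphic curve in the toral case.

For $|z| \leq r^3$, let $g_z b = yb/(1 + xb)$. Here $x = z_1/\Lambda$, and $y = 1 + O_r(1/T)$ solves $Q(x) + \delta y^2 = \delta + z_2/\Lambda$; note that $y$ is real in the spherical case. Then $Q(1 + xb) + \delta Q(yb)$ exceeds $1 + \delta Q(b)$ by $(2\Re(z_1 b) + z_2 |b|^2)/\Lambda$ in the spherical case, and by $(2z_1 b + z_2 b^2)/\Lambda$ in the toral case. Expanding the logarithm in the definition of $\chi$, we obtain
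\begin{equation}
\label{linearisation}
\sigma(g_z^{-1}) (\beta e_{\delta}) = c_z J_z \cdot (\beta \circ g_z) e^{i\langle z,\gamma \rangle} e_{\delta}.
\end{equation}
Here $|c_z| = 1$, and both $J_z(b) - 1$ and $g_z b - b$ are $O_r(1/T)$ in $C^k(D_4)$.

Let $\beta$ be as in the definition of $M_k(\delta)$; by \eqref{initial} and mollification, we may take it to be smooth. Split it into $O(r^2)$ functions $\beta_{\tau}$ that are $r$-bumps with boundedly overlapping supports. Fix a Schwartz function $\psi$ with compactly supported Fourier transform such that $\psi \geq 1$ on the unit ball, and put
\[U_{\tau}(z) = \Phi(\beta_{\tau} e^{i\langle z,\gamma \rangle} e_{\delta}), \qquad W_{\tau}(z) = \psi(z/r^2) U_{\tau}(z).\]
At each point of $Y$, the function $z \mapsto W_{\tau}(z)$ is Schwartz, with Fourier support within $O(r^{-2})$ of the image under $\gamma$ of the support of $\beta_{\tau}$. We normalise Lebesgue measure so that the ball $\mathbf{B} = \{|z| \leq r^2\}$ has volume $1$. Norms of $W_{\tau}$ are taken over both $z$ and $Y$.

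We record three consequences of \eqref{linearisation}. First, $J_z \cdot (\beta \circ g_z) - \beta$ is $O_r(1/T)$ in $C^2$, so
\begin{equation}
\label{lin1}
\|\Phi(\beta e_{\delta})\|_p \leq \Big\|\sum_{\tau} W_{\tau}\Big\|_{L^p(\mathbf{B} \times Y)} + O_r\left(T^{-1} M_2(\delta)\right).
\end{equation}
Second, for $|z| \leq r^3$,
\begin{equation}
\label{lin2}
U_{\tau}(z) = \rho(g_z^{-1}) \Phi(\beta_{\tau,z} e_{\delta}),
\end{equation}
where the $\beta_{\tau,z}$ are $r$-bumps of order $k$ with boundedly overlapping supports in $D_2$. Third,
\begin{equation}
\label{lin3}
\|W_{\tau}\|_p \ll r^{-1} M_2(\delta/r^2), \qquad \|1_{|z| > r^3} W_{\tau}\|_p \ll r^{-100} M_2(\delta/r^2).
\end{equation}
Indeed, for $|z| \leq r^3$ we use \eqref{lin2} and Lemma \ref{rescalinglemma}. For all $z$, absorbing the exponential into the bump gives $\|U_{\tau}(z)\|_p \ll (1 + |z|)^2 r^{-1} M_2(\delta/r^2)$, and $\psi$ decays rapidly. The implied constants in \eqref{lin2} and \eqref{lin3} are independent of $r$.

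\section{Proof of Proposition \ref{delocprop}: Delocalisation}
\label{delocsect}

Call $\eta$ \emph{admissible} if Proposition \ref{delocprop} holds for it. Since $\dim Y = 6$, the Sobolev inequality gives $\|v\|_{\infty} \ll s^4$ for $s$-regular $v$. Thus $\eta = 9$ is admissible. It suffices to show that if $\eta \leq 9$ is admissible, then so is $2\eta/3$.

\begin{lemma}
\label{packetlemma}
Suppose that $\eta$ is admissible. For every $p > 2$ sufficiently close to $2$,
\begin{equation}
\label{packet}
\|u_T\|_p \ll \left(\frac{1 + |\Lambda|}{T}\right)^{\eta\theta},
\end{equation}
and in the toral case $M_k(\delta_0) \ll_{\e} (1 + |\Lambda|)^{\eta\theta + \e}$.
\end{lemma}

\begin{proof}
Let $s = (1 + |\Lambda|)/T$. For a suitable constant $C$, the set on which $u_T > Cs^{\eta/2}$ has measure at most $s^{-\eta}$. Therefore
\[\|u_T\|_p^p \ll s^{\eta(p - 2)/2} + s^{4(p - 2) - 2c},\]
which gives \eqref{packet} when $p - 2 \leq c/2$.

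In the toral case, let $p \leq 4$ and put $\MM = \sup_{\delta} (1 + |\Lambda|\delta)^{-\e} M_k(\delta)$. This is finite by \eqref{initial}, and $M_2(\delta) \ll (1 + |\Lambda|\delta)^{\e} \MM$ by \eqref{Besov}. Apply Lemma \ref{Cordobalemma} at each point of $Y$, and then use Minkowski's inequality. By \eqref{lin1} and \eqref{lin3},
\[M_k(\delta) \ll M_2(\delta/r^2) + O_r\left(T^{-1} M_2(\delta)\right).\]
Choose $r$ large in terms of $\e$, and then $T_0$ large in terms of $r$. We obtain $(1 + T)^{-\e} M_k(\delta) \leq \MM/2$ whenever $T = |\Lambda|\delta \geq T_0$. The supremum defining $\MM$ may thus be restricted to $T \leq T_0$, where \eqref{initial} and \eqref{packet} apply.
\end{proof}

Decompose $L^2(Y)$ as in Appendix \ref{autoappendix}, and let $v_{\sigma}$ be the projection of $v$ to an infinite-dimensional constituent $\sigma$. For the finitely many nontempered $\sigma$, we set $\Lambda = 0$.

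\begin{lemma}
\label{componentlemma}
Let $\eta$ and $p$ be as in Lemma \ref{packetlemma}, and let $v$ be $s$-regular. Then $v_{\sigma} = v' + v''$, where
\[\|v'\|_p \ll_{\e} (1 + |\Lambda|)^{\eta\theta + \e} \log 2s, \qquad \|v''\|_2 \ll s^{-1}.\]
\end{lemma}

\begin{proof}
Projection commutes with differentiation, so $v_{\sigma}$ is $s$-regular. Suppose first that $\sigma$ is tempered, and write $v_{\sigma} = \Phi(w)$ with $w(b) = |b|^{-1} \chi(b) h(b)$. By \eqref{action}, $A$ acts on $h \in L^2(\C^{\times})$ by multiplicative translation. By the Sobolev inequality on $\C^{\times}$, all invariant derivatives of $h$ are bounded.

The Sobolev inequality along $N$ gives $\|w\|_{\infty} \ll 1$. The region $|b| \ll s^{-3}$ therefore contributes $O(s^{-3})$ to $\|w\|_2$. The Weyl element interchanges $N$ with $N^{-}$ and $0$ with $\infty$, so the region $|b| \gg s^3$ likewise contributes $O(s^2 \cdot s^{-3})$. These two pieces form $v''$.

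What remains is a sum of $O(\log 2s)$ translates by $A$ of vectors $\beta\chi$, where $\beta$ is bounded in $C^k$ and supported in a small fixed disc about $1$. Since $1 + b = (1 + b/2)^2 + (ib/2)^2$, the argument of Lemma \ref{rescalinglemma} gives $\|\Phi(\beta\chi)\|_p \ll M_k(\delta_0)$ in the toral case. We conclude by Lemma \ref{packetlemma}.

For each of the finitely many nontempered $\sigma$, we use instead the Kirillov model $L^2(\C^{\times})$, on which $A$ again acts by translation. The function $h$ representing $v_{\sigma}$ has bounded invariant derivatives. It also satisfies $h(\xi) \ll s^{O(1)} \min\{|\xi|^c,|\xi|^{-1}\}$ for some $c > 0$, by the standard bounds for Whittaker functions \cite[Section 3.2]{MV10}. Up to an error $O(s^{-1})$ in $L^2$, it is thus a sum of $O(\log 2s)$ translates of members of a bounded subset of $C_c^{\infty}(\C^{\times})$. These form a bounded set of smooth vectors, and so give uniformly bounded functions on $Y$.
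\end{proof}

\begin{proof}[Proof of Proposition \ref{delocprop}]
Suppose that $\eta$ is admissible and that $\mu(E) \leq s^{-2\eta/3}$. We may assume that $s$ is large.

The holomorphic Casimir operator is a quadratic expression in which each monomial has at most one factor tangent to $N^{-}$. Its eigenvalue on $\sigma$ has absolute value $\asymp |\Lambda|^2$ for large $\Lambda$. Applying a high power of it to $v$, we see that the constituents with $|\Lambda| > s^{3/5}$ contribute $O(s^{-10})$ to $\|v\|_2$. For each of the others, Lemma \ref{componentlemma} and H\"{o}lder's inequality give
\[\|1_E v_{\sigma}\|_2 \ll \mu(E)^{\theta} s^{3\eta\theta/5 + \e} + s^{-1} \ll s^{-4c_1}, \qquad c_1 = \frac{\eta\theta}{80}.\]

Let $\TT$ be the average of the operators $T_{\pp} + T_{\pp^2}$ provided by Lemma \ref{densitylemma}. All of its eigenvalues are $O(s^{c_1})$. Among the constituents with $|\Lambda| \leq s$, the eigenvalue is $O(s^{-c_2})$ with at most $O(s^{c_1})$ exceptions. Since $v$ is Hecke subharmonic, $0 \leq v \leq \TT v$. We separate the locally constant part of $v$, which is bounded, the constituents with $|\Lambda| > s^{3/5}$, the nonexceptional constituents, and the exceptional ones. This gives
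\[\|1_E v\|_2 \leq \|1_E \TT v\|_2 \ll s^{c_1} \mu(E)^{1/2} + s^{c_1 - 10} + s^{-c_2} + s^{2c_1 - 4c_1}.\]
Every term is at most a negative power of $s$, so $2\eta/3$ is admissible.
\end{proof}

In particular, \eqref{packet} now holds for every $\eta > 0$, provided that $p$ is close enough to $2$.

\section{Velocity Averaging}
\label{velocitysect}

From now on, we are in the spherical case, with $2 < p \leq 4$ and $T = t\delta$. Unlabelled norms are in $L^{p/2}(Y)$, and dot products are taken in $\C = \R^2$.

\subsection{Kernels}

Define $\FF(\beta \otimes \overline{\beta'}) = \Phi(\beta e_{\delta}) \overline{\Phi(\beta' e_{\delta})}$, and extend $\FF$ linearly to kernels $\kappa(b,b')$. We say that $\kappa$ has \emph{type $r$} if it is supported where $b,b' \in D_2$ and $|b - b'| \ll 1/r$, and if its derivatives of order $j$ are $O(r^j)$. Only orders $j \leq k$ will be needed.

Suppose that such a kernel is supported on a single product of discs of radius $O(1/r)$. A Fourier series expansion and Lemma \ref{rescalinglemma} then give $\|\FF(\kappa)\| \ll r^{-2} M_2(\delta/r^2)^2$; ten derivatives suffice for this. For a general kernel of type $r$, it follows that
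\begin{equation}
\label{kernelbound}
\|\FF(\kappa)\| \ll M_2(\delta/r^2)^2.
\end{equation}

Let $\nabla_N$ be the gradient along $N$, and let $H$ generate the dilations $a_s : b \mapsto e^s b$. We have $\nabla e_{\delta} = iT\xi e_{\delta}$, where $\xi(b) = 2b/(1 + \delta|b|^2)$. The map $\xi$ is a diffeomorphism of $D_4$ onto a disc, so we may define $q$ by $q(\xi(b)) = b \cdot \xi(b)$. Then $q(\xi) = |\xi|^2/2 + O(\delta)$, with all derivatives. Writing $\xi' = \xi(b')$ and differentiating \eqref{action}, we obtain
\begin{align}
\label{Neq}
\nabla_N \FF(\kappa) & = -\FF\left(iT(\xi - \xi')\kappa + (\nabla + \nabla')\kappa\right), \\
\label{Heq}
H \FF(\kappa) & = -\FF\left(iT(q(\xi) - q(\xi'))\kappa + (b \cdot \nabla + b' \cdot \nabla' + 2)\kappa\right).
\end{align}

\subsection{The Averaging Lemma}

Let $\varpi$ be a radial Schwartz function whose Fourier transform equals $1$ on $D_1$ and is supported in $D_2$. Put
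\[\Pi_{\ell} = \ell^{-2} \int_{\C} \varpi(x/\ell) \rho(n(x)) \, dx, \qquad \Delta_{\ell} = \Pi_{\ell} - \Pi_{2\ell}.\]
Thus $\Delta_{\ell}$ localises to frequencies $\asymp 1/\ell$ for the action of $N$, and $\|\Delta_{\ell} \nabla_N f\| \ll \ell^{-1} \|f\|$. Furthermore,
\begin{equation}
\label{highpass}
1 - \Pi_{\ell} = \ell \nabla_N \cdot \Xi_{\ell},
\end{equation}
where $\Xi_{\ell}$ is convolution along $N$ with a vector-valued function of bounded $L^1$-norm.

\begin{lemma}
\label{velocitylemma}
Let $\kappa$ have type $r_0$, let $r \geq r_0$, and let $\ell \leq r^{-2}$. Suppose that either $r = r_0$ or $T\ell \geq r^2$. Then
\[\|\Delta_{\ell} \FF(\kappa)\| \ll r^{-\theta} \mathfrak{m}, \qquad \mathfrak{m} = \sup_{1 \leq u \leq r} M_2(\delta/u^2)^2.\]
\end{lemma}

\begin{proof}
We first reduce to the case $r = r_0$. If $r > r_0$, split $\kappa$ into a kernel of type $r$ and kernels $\kappa_d$ supported where $|b - b'| \asymp d$, for dyadic $1/r \leq d \ll 1/r_0$. We can write $\kappa_d = d^{-1} (\xi - \xi') \cdot \widetilde{\kappa}_d$, where $\widetilde{\kappa}_d$ has type $\max\{1,1/d\}$. By \eqref{kernelbound} and \eqref{Neq},
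\[\|\Delta_{\ell} \FF(\kappa_d)\| \ll \frac{1}{Td} \left(\frac{1}{\ell} + \frac{1}{d}\right) \mathfrak{m}.\]
The sum over $d$ is $O(r\mathfrak{m}/(T\ell)) = O(\mathfrak{m}/r)$, which is acceptable.

Now let $\kappa$ have type $r$. Choose a bump function $\zeta$ on $D_1$ with integral $1$. For $c \in D_3$, put
\[\kappa_c = r^2 \zeta(r(b - c)) \kappa, \qquad f_c = \FF(\kappa_c).\]
Then $\FF(\kappa) = \int_{D_3} f_c \, dc$ and $\|f_c\| \ll \mathfrak{m}$. Put $y(c) = \nabla q(\xi(c))$ and $H_y = H - y \cdot \nabla_N$. On the support of $\kappa_c$,
\[q(\xi) - q(\xi') - y(c) \cdot (\xi - \xi') = (\xi - \xi') \cdot \int_0^1 \left(\nabla q(\xi' + u(\xi - \xi')) - y(c)\right) \, du.\]
The integral is $O(1/r)$ and has bounded derivatives. So \eqref{Neq} and \eqref{Heq} yield the transport equation
\begin{equation}
\label{transport}
H_{y(c)} f_c = r^{-1} \nabla_N \cdot f_c' + r f_c'', \qquad \|f_c'\| + \|f_c''\| \ll \mathfrak{m}.
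\end{equation}

We have $\exp(sH_y) = n((1 - e^s)y) a_s$. Let $s_0 = \ell r^{1/2} \leq 1$, and let $A_y$ be the average of $\rho(\exp(sH_y))$ over $|s| \leq s_0$. Conjugation by $\exp(sH_y)$ multiplies $\nabla_N$ by $e^s$. Integrating \eqref{transport} therefore gives
\begin{equation}
\label{transporterror}
\|\Delta_{\ell}(f_c - A_{y(c)} f_c)\| \ll s_0 \left(\frac{1}{r\ell} + r\right) \mathfrak{m} \ll r^{-1/2} \mathfrak{m}.
\end{equation}

It remains to estimate the operator
\[\mathcal{A} : (f_c)_{c \in D_3} \mapsto \Delta_{\ell} \int_{D_3} A_{y(c)} f_c \, dc.\]
It is bounded from $L^1(D_3 \times Y)$ to $L^1(Y)$. On $L^2$, each $A_y$ is self-adjoint, and $c \mapsto y(c)$ is a diffeomorphism with Jacobian $\asymp 1$. Hence
\[0 \leq \mathcal{A}\mathcal{A}^{\ast} \leq \Delta_{\ell} \left(\int_{\C} V(y) A_y^2 \, dy\right) \Delta_{\ell}^{\ast}\]
for a fixed nonnegative $V \in C_c^{\infty}(\C)$. Now $A_y^2$ is an average of $\rho(\exp(sH_y))$ over $|s| \leq 2s_0$ with density $O(1/s_0)$. By the spectral theorem for $N$ and the decay of $\widehat{V}$,
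\[\left\|\Delta_{\ell} \int_{\C} V(y) \rho(n((1 - e^s)y)) \, dy\right\|_{L^2 \to L^2} \ll \left(1 + \frac{|s|}{\ell}\right)^{-2}.\]
It follows that $\|\mathcal{A}\|_{L^2 \to L^2}^2 \ll \ell/s_0 = r^{-1/2}$. Since $2/p = (1 - 4\theta) + 4\theta/2$, the Riesz--Thorin theorem shows that $\mathcal{A}$ has norm $O(r^{-\theta})$ on $L^{p/2}$. Together with \eqref{transporterror}, this proves the lemma.
\end{proof}

\section{Proofs of Propositions \ref{capprop} and \ref{decompprop}}
\label{capsect}

\begin{proof}[Proof of Proposition \ref{capprop}]
Choose $2 < p \leq 8/3$ such that \eqref{packet} holds. Then $\theta \leq 1/8$, and $\alpha = \eta\theta$ satisfies $\alpha \leq \theta/100$. Let
\[\MM = \sup_{0 < \delta \leq \delta_0} \delta^{\alpha} M_k(\delta).\]
This is finite by \eqref{initial}, and \eqref{Besov} gives $M_2(\delta) \ll \delta^{-\alpha} \MM$. We show that $\MM \ll 1$.

Let $r$ be a large power of $2$, and suppose that $T = t\delta$ exceeds a constant $T_0$ that is large in terms of $r$. We use the notation of Section \ref{linearsect}, and begin by bounding the square function. By \eqref{lin2}, for $|z| \leq r^3$ the sum $\sum_{\tau} |U_{\tau}(z)|^2$ is a translate of
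\[f = \sum_{\tau} |\Phi(\beta_{\tau,z} e_{\delta})|^2 = \FF(\kappa),\]
where $\kappa$ has type $r$. Let $\ell_1 \in [1/T,2/T)$ be a power of $2$, and write
\[f = (1 - \Pi_{\ell_1}) f + \sum_{\ell_1 \leq \ell < r^{-2}} \Delta_{\ell} f + \Pi_{r^{-2}} f,\]
with $\ell$ dyadic. By \eqref{kernelbound}, \eqref{Neq}, and \eqref{highpass}, the first term has norm $O(r^{-1} M_2(\delta/r^2)^2)$.

To the term $\Delta_{\ell} f$, we apply Lemma \ref{velocitylemma} with the pair $(r_0,r)$ there replaced by $(r,r_{\ell})$, where
\[r_{\ell} = \max\left\{r, \min\{T\ell,1/\ell\}^{1/2}\right\}.\]
This gives the bound $O(r_{\ell}^{-\theta + 4\alpha} \delta^{-2\alpha} \MM^2)$. There are $O(\log r)$ values of $\ell$ with $r_{\ell} = r$, and the others form two geometric series. The first two terms therefore contribute $O(r^{-\theta/2} \delta^{-2\alpha} \MM^2)$.

For the last term, let $w = \beta_{\tau,z} e_{\delta}$. The phase of $w$ is $T$ times a function with nondegenerate Hessian. By stationary phase, the Fourier transform of $\nabla^j w$ is $O_r(T^{j - 1})$ for $j \leq 2$. Hence $\|h \ast w\|_{(T)} \ll_r T^{-1} \|h\|_2$ for $h$ supported in $D_1$. Lemma \ref{dominationlemma} and duality give
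\[\int_{D_1} \rho(n(x)) |\Phi(w)|^2 \, dx \ll_r u_T^2.\]
Covering $\C$ by unit discs and using \eqref{packet}, we obtain $\|\Pi_{r^{-2}} f\| \ll_r \delta^{-2\alpha}$.

The region $|z| > r^3$ is controlled by \eqref{lin3}. Altogether, with $C_r$ depending on $r$,
\[\Big\|\Big(\sum_{\tau} |W_{\tau}|^2\Big)^{1/2}\Big\|_p \ll \delta^{-\alpha} \left(C_r + r^{-\theta/4} \MM\right).\]
We also have, by \eqref{lin3},
\[r^{2\theta} \Big(\sum_{\tau} \|W_{\tau}\|_p^p\Big)^{1/p} \ll M_2(\delta/r^2) \ll \delta^{-\alpha} r^{2\alpha} \MM.\]
Apply Lemma \ref{refinedlemma} at each point of $Y$, integrate using H\"{o}lder's inequality, and insert the result in \eqref{lin1}. This gives
\[\delta^{\alpha} M_k(\delta) \ll r^{\e} \left(C_r + r^{-\theta/4} \MM\right)^{1 - 4\theta} \left(r^{2\alpha} \MM\right)^{4\theta} + r^{-1} \MM + O_r(T^{-1} \MM).\]
Since $(1 - 4\theta)\theta/4 \geq \theta/8$ and $8\alpha\theta \leq \theta/100$, we can fix $\e$, then $r$, and then $T_0$ so that
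\[\delta^{\alpha} M_k(\delta) \leq C \MM^{4\theta} + \frac{\MM}{2} \qquad \text{whenever $t\delta \geq T_0$.}\]
When $t\delta \leq T_0$, \eqref{initial} and \eqref{packet} give $\delta^{\alpha} M_k(\delta) \ll (t\delta)^{\alpha} \ll 1$. As $4\theta < 1$, we conclude that $\MM \ll 1$, and hence
\begin{equation}
\label{final}
M_2(\delta) \ll \delta^{-\alpha}.
\end{equation}

Finally, let $\beta$ be as in the proposition. Cut it into $O(1)$ pieces, rotate each piece to $b = 0$, and dilate. Since $v_0(\sqrt{\delta} b) = \pi^{-1/2} (1 + \delta|b|^2)^{-1} e_{\delta}(b)$, we get $\|\Phi(\beta v_0)\|_p \ll r^{-1} M_2(\delta_0/r^2) \ll r^{-1 + 2\alpha}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decompprop}]
Let $P_1,P_2,P_3$ be the elements of the Lie algebra corresponding to the standard basis of $\R^3$. Then
\[P_j \GG(\kappa) = \GG\left(it(\omega_j - \omega_j')\kappa + \mathcal{D}_j \kappa\right),\]
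where $\mathcal{D}_j$ is a first order differential operator independent of $t$. A kernel vanishing near the diagonal has the form $\sum_j (\omega_j - \omega_j')\kappa_j$. For such a kernel, $\GG(\kappa) = t^{-1} (\sum_j P_j f_j + f_0)$ with $\|f_j\| \ll 1$, which has the required form.

By a partition of unity, we may now suppose that $\kappa$ is supported near a point of the diagonal. The conclusion is unaffected by translation by a fixed element of $G$. We may therefore replace $\GG(\kappa)$ by $f = \FF(\kappa)$, where $\delta = \delta_0$ and $\kappa$ has type $1$. We may also take $\ell$ and $\ell'$ to be powers of $2$, and write
\[f = (1 - \Pi_{\ell}) f + (\Pi_{\ell} - \Pi_{\ell'}) f + \Pi_{\ell'} f.\]
The first term has the form $\ell \sum_Z Z f_Z$ by \eqref{highpass}.

The second term is $f^{\flat}$. It is the sum of $\Delta_u f$ over dyadic $\ell \leq u < \ell'$. Apply Lemma \ref{velocitylemma} with $r_0 = 1$ and $r = \max\{1,\min\{Tu,1/u\}^{1/2}\}$. By \eqref{final},
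\[\|f^{\flat}\| \ll \sum_u \min\{tu,1/u\}^{-\theta/4} \ll (t\ell)^{-\theta/4} + \ell'^{\theta/4}.\]

The third term is $f^{\sharp}$. By \eqref{action}, each $Z$ acts on kernels as $it(h_Z(b) - h_Z(b'))$ plus a fixed first order operator, where $h_Z$ is smooth. The difference $h_Z(b) - h_Z(b')$ is the dot product of $\xi - \xi'$ with a smooth function. Thus \eqref{Neq} gives $Zf = \nabla_N \cdot f' + f''$ with $\|f'\| + \|f''\| \ll 1$. Now
\[Z f^{\sharp} = \ell'^{-2} \int_{\C} \varpi(x/\ell') \rho(n(x)) \left(\Ad(n(-x)) Z\right) f \, dx,\]
and $\Ad(n(-x)) Z$ is polynomial in $x$. An integration by parts in $x$ shows that $\|Z f^{\sharp}\| \ll 1/\ell'$.
\end{proof}

\appendix

\section{Automorphic Machinery}
\label{autoappendix}

\subsection{The Spectral Decomposition}

A prime $\pp$ is \emph{good} if $D$ splits at $\pp$ and $K_f$ contains a maximal compact subgroup of $D_{\pp}^{\times}$. Let $\Sigma_j$ be summation over the sphere of radius $j$ in the Hecke tree at $\pp$. Then
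\[T_{\pp} = (\Nm\pp)^{-1/2} \Sigma_1, \qquad T_{\pp^2} = (\Nm\pp)^{-1} (\Sigma_2 + 1).\]
These operators are self-adjoint, commute with $G$, and have norm $O(\Nm\pp)$.

The space $L^2(Y)$ is the orthogonal sum of the locally constant functions and of infinite-dimensional irreducible representations $\sigma$ of $G$, on each of which $T_{\pp}$ acts by a scalar $\lambda_{\sigma}(\pp)$. The nontempered $\sigma$ correspond to Laplacian eigenvalues in $(0,1)$, so they are finite in number. The Jacquet--Langlands correspondence attaches to $\sigma$ a cuspidal representation $\pi_{\sigma}$ of $\PGL_2(\mathbb{A}_F)$ with the same Hecke eigenvalues. Its level is bounded, and its analytic conductor is $(2 + |\Lambda|)^{O(1)}$. The map $\sigma \mapsto \pi_{\sigma}$ has fibres of bounded size.

Let $\XX$ be the finite group of Hecke characters of order at most $2$ that are unramified at every good prime. The adjoint lift $\ad \pi_{\sigma}$ has Hecke eigenvalues $\lambda_{\sigma}(\pp)^2 - 1$. It is an isobaric sum of nontrivial members of $\XX$ and of at most one cuspidal representation of $\GL_2$ or $\GL_3$ \cite{GJ78}. It determines $\pi_{\sigma}$ up to a twist by $\XX$ \cite[Theorem 4.1.2]{Ram00}.

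\subsection{Cancellation over Primes}

We use the zero density estimate of Thorner and Zaman \cite{TZ21} in the following form. Consider the cuspidal representations $\pi$ of $\GL_n(\mathbb{A}_F)$ with central character of finite order and analytic conductor at most $\mathcal{Q}$. For $0 < a \leq 1/2$, the total number of zeroes of their $L$-functions with real part greater than $1 - a$ and height at most $\mathcal{Q}$ is $O(\mathcal{Q}^{Ca})$. The constants depend only on $n$ and $F$.

\begin{lemma}
\label{densitylemma}
For every $0 < c_1 < 1$, there exists $c_2 > 0$ such that the following holds for large $s$. There are weights $w_{\pp} \geq 0$ with sum $1$, supported on good primes of norm $\asymp s^{c_1}$, such that the eigenvalue of
\[\TT = \sum_{\pp} w_{\pp} (T_{\pp} + T_{\pp^2})\]
is $O(s^{-c_2})$ on all but $O(s^{c_1})$ of the constituents $\sigma$ with $|\Lambda| \leq s$.
\end{lemma}

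\begin{proof}
Let $P = s^{c_1}$, and fix a nonzero smooth $V \geq 0$ supported in $[1,2]$. The values of the characters in $\XX$ divide the good primes into $|\XX|$ classes. Let $w_{\pp}$ be $P^{-1} V(\Nm\pp/P) \log \Nm\pp$ times a factor depending on the class, chosen so that each class has weight $1/|\XX|$. These factors are bounded, by the Chebotarev density theorem. By construction, $\sum_{\pp} w_{\pp} \psi(\pp) = 0$ for nontrivial $\psi \in \XX$.

The eigenvalue of $\TT$ on $\sigma$ is therefore a bounded linear combination of the sums
\[S(\pi) = \frac{1}{P} \sum_{\pp} \lambda_{\pi}(\pp) V\left(\frac{\Nm\pp}{P}\right) \log \Nm\pp.\]
Here $\pi$ runs over the twists by $\XX$ of $\pi_{\sigma}$ and of the cuspidal constituent of $\ad \pi_{\sigma}$ of degree at least $2$, if there is one. Each $\pi$ arises from $O(1)$ constituents $\sigma$, and has analytic conductor at most $\mathcal{Q} = s^{C'}$ for a constant $C' \geq 1$.

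Choose $0 < a < 1/20$ so small that $\mathcal{Q}^{Ca} \leq P$. After $O(P)$ constituents are discarded, none of the functions $L(z,\pi)$ has a zero with real part greater than $1 - a$ and height at most $\mathcal{Q}$. The Mellin transform of $V$ decays rapidly, so the explicit formula gives $S(\pi) \ll P^{-a} \log \mathcal{Q}$. The higher prime powers contribute $O(P^{-1/10 + \e})$, by the bound $(\Nm\pp)^{1/2 - 1/(n^2 + 1)}$ for the Satake parameters on $\GL_n$. We may take $c_2 = ac_1/2$.
\end{proof}

\section{Decoupling Inequalities}
\label{decouplingappendix}

In this appendix, $r \geq 2$, and the $W_{\tau}$ are Schwartz functions on Euclidean space. The Fourier transform of $W_{\tau}$ is supported within $O(r^{-2})$ of a cap $\tau$ of diameter $O(1/r)$ on one of the graphs of Section \ref{linearsect}. The caps are centred above the points of a $1/r$-separated set, up to bounded multiplicity. We assume that $2 \leq p \leq 4$.

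\begin{lemma}
\label{Cordobalemma}
In the toral case, $\|\sum_{\tau} W_{\tau}\|_p \ll (\sum_{\tau} \|W_{\tau}\|_p^2)^{1/2}$.
\end{lemma}

\begin{proof}
This is the biorthogonality argument of Fefferman and C\'{o}rdoba \cite{Fef73}. The graph is that of a holomorphic function $h$ with $h'' = 1/2 + O(\delta)$. If $\xi_1 + \xi_2 = \xi_3 + \xi_4$, then
\[|h(\xi_1) + h(\xi_2) - h(\xi_3) - h(\xi_4)| \asymp |\xi_1 - \xi_3| |\xi_1 - \xi_4|.\]
Hence the $O(r^{-2})$-neighbourhoods of the sets $\tau + \tau'$ have bounded overlap, and Plancherel's theorem gives the case $p = 4$. The case $p = 2$ is immediate.

The Fourier support of $W_{\tau}$ lies in a box whose double is still within $O(r^{-2})$ of the graph. Let $P_{\tau}$ be a smooth Fourier multiplier that is adapted to this box and equal to $1$ on it. The map $(f_{\tau}) \mapsto \sum_{\tau} P_{\tau} f_{\tau}$ is bounded from $\ell^2 L^p$ to $L^p$ for $p = 2$ and for $p = 4$, and we interpolate.
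\end{proof}

In the spherical case, we use the refined decoupling theorem of Guth, Iosevich, Ou, and Wang \cite[Theorem 4.2]{GIOW20}, which reads as follows at the exponent $4$ in $\R^3$. Let $f = \sum_{\mathbf{T}} f_{\mathbf{T}}$ be a sum of wave packets with comparable $L^4$-norms. Each $f_{\mathbf{T}}$ has Fourier support within $O(r^{-2})$ of a cap, and is negligible outside the dilate $r^{\e} \mathbf{T}$ of an $r \times r \times r^2$ tube $\mathbf{T}$ normal to that cap. Let $\Omega$ be a union of cubes of side $r$ in a ball of radius $O(r^2)$, each of which meets at most $n$ of the dilated tubes. Then
\begin{equation}
\label{GIOW}
\|f\|_{L^4(\Omega)}^4 \ll r^{O(\e)} n \sum_{\mathbf{T}} \|f_{\mathbf{T}}\|_4^4.
\end{equation}

\begin{lemma}
\label{refinedlemma}
In the spherical case, put
\[\mathcal{S} = \Big\|\Big(\sum_{\tau} |W_{\tau}|^2\Big)^{1/2}\Big\|_p, \qquad \mathcal{N} = r^{2\theta} \Big(\sum_{\tau} \|W_{\tau}\|_p^p\Big)^{1/p}.\]
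Then $\|\sum_{\tau} W_{\tau}\|_{L^p(\mathbf{B})} \ll_{\e} r^{\e} \mathcal{S}^{1 - 4\theta} \mathcal{N}^{4\theta} + r^{-10} \mathcal{N}$, where $\mathbf{B}$ is the ball of radius $r^2$.
\end{lemma}

\begin{proof}
The assertion is unchanged if the measure is rescaled. We use Lebesgue measure and normalise so that $\sum_{\tau} \|W_{\tau}\|_p^p = 1$.

For each $\tau$, tile $\R^3$ by tubes $\mathbf{T}$ normal to $\tau$. Choose a nonnegative Schwartz partition of unity $\zeta_{\mathbf{T}}$ adapted to this tiling, with Fourier support in the dual box. Put $f_{\mathbf{T}} = \zeta_{\mathbf{T}} W_{\tau}$, so that $\sum_{\mathbf{T}} \|f_{\mathbf{T}}\|_p^p \leq 1$. Bernstein's inequality gives $\|W_{\tau}\|_{\infty} \ll 1$, so $f_{\mathbf{T}}$ is negligible outside $r^{\e} \mathbf{T}$. At a cost of $O(r^{-10})$, we discard the tubes whose dilates are far from $\mathbf{B}$ and those with $\|f_{\mathbf{T}}\|_4 \leq r^{-100}$.

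The remaining tubes fall into $O(\log r)$ families, in each of which $\|f_{\mathbf{T}}\|_4 \asymp \lambda \vol(\mathbf{T})^{1/4}$ for some $\lambda$. Fix a family, let $f$ be its sum, and let $V$ be the sum of the volumes of its tubes. By Bernstein's inequality, $\lambda^p \vol(\mathbf{T}) \ll \|f_{\mathbf{T}}\|_p^p$, whence $\lambda V^{1/p} \ll 1$.

Cover $\mathbf{B}$ by cubes of side $r$. Those that meet no dilated tube contribute negligibly. For dyadic $n \ll r^{2 + O(\e)}$, let $\Omega$ be the union of those that meet $\asymp n$ dilated tubes of the family. Then $\vol(\Omega) \ll r^{O(\e)} V/n$.

The part of $f$ coming from $\tau$ is at most $|W_{\tau}|$ in absolute value, and has Fourier support within $O(1/r)$ of $\tau$. Orthogonality on each cube, followed by H\"{o}lder's inequality, therefore gives
\[\|f\|_{L^2(\Omega)} \ll \vol(\Omega)^{\theta} \mathcal{S} \ll r^{O(\e)} (V/n)^{\theta} \mathcal{S}.\]
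On the other hand, \eqref{GIOW} gives $\|f\|_{L^4(\Omega)} \ll r^{O(\e)} \lambda (nV)^{1/4}$. Hence
\[\|f\|_{L^p(\Omega)} \leq \|f\|_{L^2(\Omega)}^{1 - 4\theta} \|f\|_{L^4(\Omega)}^{4\theta} \ll r^{O(\e)} \mathcal{S}^{1 - 4\theta} \left(n^{\theta} \lambda V^{1/p}\right)^{4\theta} \ll r^{O(\e)} \mathcal{S}^{1 - 4\theta} \mathcal{N}^{4\theta}.\]
Summing over the $O(\log^2 r)$ choices of $\lambda$ and $n$ completes the proof.
\end{proof}

\end{document}
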